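\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=0.9in]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\LL}{\mathbb L}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\Scal}{\mathcal S}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\Jbar}{\overline{\mathcal J}}
\newcommand{\Hb}{\overline{\mathcal H}}
\newcommand{\M}{\mathsf M}
\newcommand{\DM}{\mathrm{DM}}
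\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\End}{\mathcal{E}nd}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}

\title{Universal compactified Jacobians and Hitchin systems:\\ motivic invariance in every rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The rational cohomology of a fine compactified universal Jacobian over $\Mbar_{g,n}$ is known to be independent of the degree and the stability condition. We strengthen this theorem in two directions: from cohomology to motives, and from line bundles to Higgs bundles of arbitrary rank. Any two fine compactified universal Hitchin systems of the same rank have isomorphic rational motives over $\Mbar_{g,n}$. Hence they have the same Hodge structures and the same Chow groups.

Full support fails in higher rank. We replace it by an invariance theorem for fine minimal models of the Picard varieties of an arbitrary family of curves, with no hypothesis on the degenerate fibers. The Appendix shows that the main result is false with integral coefficients.
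\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Universal compactified Jacobians}

We work over $\C$ and fix $g,n\geq0$ with $2g-2+n>0$. A Pagani--Tommasi stability condition $\sigma$ of degree $d$ determines a nonsingular proper Deligne--Mumford stack $\Jbar^d_{g,n}(\sigma)$ over $\Mbar_{g,n}$, which extends the universal Jacobian \cite{PT}. These stacks are in general not isomorphic to one another. For $n=0$ they need not even be birational \cite[Theorem 1.7]{BFV}. Nevertheless, the following holds.

\begin{theorem}[{\cite[Theorem 1.2]{PPSW}}]\label{old}
The Hodge structure $H^*(\Jbar^d_{g,n}(\sigma),\Q)$ is independent of $d$ and $\sigma$. The isomorphisms can be taken equivariant for any Young subgroup of $S_n$ preserving the two stability conditions.
\end{theorem}

Pandharipande, Petersen, Schmitt and Wood derive this from the full support theorem of Migliorini--Shende--Viviani \cite{MSV}. They give a second proof by matching boundary strata. See also \cite{BMSY} and \cite[Corollary B]{FPV}.

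For vector bundles of higher rank, the Betti numbers vary with $d$ already on a fixed nonsingular curve; see \cite[\S1.3]{PPSW}. We show that Theorem \ref{old} extends in full to \emph{Higgs bundles} of any rank, and that it holds for motives.

\subsection{Compactified universal Hitchin systems}

Let $\mathfrak M$ be the nonsingular stack of curves obtained from stable $n$-pointed curves of genus $g$ by inserting chains of rational curves at some nodes. On such a curve put $L=\omega_C(p_1+\dots+p_n)$. This line bundle is pulled back from the stable model. Let $\mathfrak H^{r,d}$ be the stack of triples
\[
(C,E,\theta),\qquad C\in\mathfrak M,\quad E\text{ a vector bundle of rank $r$ and degree $d$},\quad \theta\colon E\to E\otimes L.
\]
The characteristic polynomial of $\theta$ defines the Hitchin map to the vector bundle
\[
\Acal=\bigoplus_{i=1}^r\pi_*L^{\otimes i}\longrightarrow\Mbar_{g,n},
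\]
where $\pi$ is the universal curve. Let $\Acal^\circ\subset\Acal$ be the locus where both $C$ and the spectral curve are nonsingular.

\begin{defin}\label{stab}
A \emph{fine stability condition} of rank $r$ and degree $d$ is an open substack $\sigma\subset\mathfrak H^{r,d}$ with the following properties.
\begin{enumerate}[(i)]
\item It is connected, contains the preimage of $\Acal^\circ$, and is preserved by scaling $\theta$.
\item Every automorphism of an object of $\sigma$ acting trivially on the stable model is a scalar.
\item Its $\Gm$-rigidification $\Hb^{r,d}_{g,n}(\sigma)$ is proper over $\Acal$.
\end{enumerate}
We call $h\colon\Hb^{r,d}_{g,n}(\sigma)\to\Acal$ a \emph{fine compactified universal Hitchin system}.
\end{defin}

A Pagani--Tommasi stability condition gives an example of rank one, namely the vector bundle
\begin{equation}\label{rankone}
\Hb^{1,d}_{g,n}(\sigma)=\Jbar^d_{g,n}(\sigma)\times_{\Mbar_{g,n}}\Acal
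\end{equation}
over the compactified Jacobian. In any rank, every nondegenerate polarization gives an example (Proposition \ref{exist}). Its points are Gieseker--Higgs bundles, as studied by Balaji--Barik--Nagaraj \cite{BBN} and Donagi--Fernandez Herrero \cite{DH}. Such polarizations exist if $n\geq1$ and $\gcd(r,d)=1$. They also exist if $n=0$ and $\gcd(d+r(1-g),r(2g-2))=1$.

Chow groups and motives have rational coefficients unless stated otherwise. We write $\M(Y/B)$ for the cohomological motive of $Y$ over $B$; see \S\ref{motives}.

\begin{theorem}\label{main}
Let $r\geq1$, and let $\sigma,\sigma'$ be fine stability conditions of rank $r$ and arbitrary degrees $d,d'$. Let $G\subseteq S_n$ be any subgroup preserving both. Put $\Hb=\Hb^{r,d}_{g,n}(\sigma)$ and $\Hb'=\Hb^{r,d'}_{g,n}(\sigma')$. There is an algebraic cycle $Z$ on $\Hb\times_\Acal\Hb'$ which induces $G$-equivariant isomorphisms
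\[
Rh_*\Q\cong Rh'_*\Q\qquad\text{and}\qquad \M(\Hb/\Mbar_{g,n})\cong\M(\Hb'/\Mbar_{g,n}).
\]
In particular, there are graded $G$-equivariant isomorphisms
\[
H^*(\Hb,\Q)\cong H^*(\Hb',\Q)\qquad\text{and}\qquad \CH^*(\Hb)\cong\CH^*(\Hb')
\]
of modules over $H^*(\Mbar_{g,n},\Q)$ and $\CH^*(\Mbar_{g,n})$ respectively. The first respects Hodge structures and the perverse filtrations of the Hitchin maps.
\end{theorem}

By \eqref{rankone} and homotopy invariance, the case $r=1$ already strengthens Theorem \ref{old}.

\begin{corollary}\label{jac}
The relative Chow motive of $\Jbar^d_{g,n}(\sigma)$ over $\Mbar_{g,n}$ is independent of $d$ and $\sigma$, equivariantly for any subgroup of $S_n$ preserving the stability conditions. So are its absolute Chow motive and each of its Chow groups.
\end{corollary}

The support argument for Theorem \ref{old} is unavailable in higher rank. For $n=0$, the complex $Rh_*\Q$ has summands with smaller support even over a nonsingular curve \cite{dCHM}. We use a general statement in which the boundary plays no role.

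Let $A$ be a nonsingular connected quasi-projective variety. More generally, $A$ may be a nonsingular connected Deligne--Mumford stack with a vector bundle whose frame bundle is a quasi-projective variety. Let $\Sigma\to A^\circ$ be a smooth projective family of connected curves of genus $q$ over a dense open subset of $A$.

\begin{defin}\label{model}
A \emph{fine minimal model} of $\Pic^e_{\Sigma/A^\circ}$ is a proper representable morphism $h\colon X\to A$ extending $\Pic^e_{\Sigma/A^\circ}\to A^\circ$, with $X$ nonsingular and connected, such that:
\begin{enumerate}[(a)]
\item $\omega_X$ is the pullback of a line bundle on $A$;
\item the $\Gm$-gerbe over $\Pic^e_{\Sigma/A^\circ}$ given by the Picard stack extends to $X$.
\end{enumerate}
\end{defin}

\begin{theorem}\label{general}
Let $h\colon X\to A$ and $h'\colon X'\to A$ be fine minimal models of $\Pic^e_{\Sigma/A^\circ}$ and $\Pic^{e'}_{\Sigma/A^\circ}$, for any $e,e'\in\Z$. Then some $Z\in\CH_{\dim X}(X\times_AX')$ induces an isomorphism $Rh_*\Q\cong Rh'_*\Q$.
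\end{theorem}

There is no coprimality hypothesis on $e$ and $e'$. The maps $h$ and $h'$ need not be flat or projective.

\begin{remark}
Condition (b) cannot be dropped. Let $H$ be the polarization of a general K3 surface of degree two. The Picard varieties of curves in $|2H|$ have hyperk\"ahler compactifications of type $K3^{[5]}$ in odd degree and of type OG10 in even degree \cite{dCRS}. Both satisfy (a), but their second Betti numbers are $23$ and $24$.
\end{remark}

Degree independence for Higgs bundles on a \emph{fixed nonsingular curve} is well established. It was proved for Betti numbers by Mellit \cite{Mel}, for Hodge numbers by Groechenig--Wyss--Ziegler \cite{GWZ}, and for motives by Hoskins--Pepin Lehalleur \cite{HPL}. Maulik--Shen--Yin \cite{MSY} proved it for Chow motives over the Hitchin base. They also treat compactified Jacobians of integral planar curves, which is the closest precedent for Corollary \ref{jac}.

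Our proof of Theorem \ref{general} follows the strategy of integrating along Hitchin fibers, introduced in \cite{GWZ} and made motivic by Loeser--Wyss \cite{LW}. Our use of the gerbe is modelled on Lichtenbaum's duality \cite{Lic} and on the $p$-adic arguments of \cite{GWZ,COW}. The idea of passing from Grothendieck classes to motives by unique decomposition appears in G\"ottsche \cite{Got}. Lifting a cohomological isomorphism by conservativity on abelian motives is the method of \cite{HPL}. To apply it, we prove that the nilpotent cone over every stable curve has an abelian motive.

\subsection{Further invariance properties}

Theorem \ref{main} is sharp in two respects. The isomorphism cannot in general be made multiplicative, even for $r=1$ \cite{BMSY}. Moreover, the statement fails for cycles and motives with integral coefficients; see Appendix \ref{app}.

We do not treat degenerate stability conditions. For $r=1$, Wu \cite{Wu} has extended Theorem \ref{old} to degenerate polarizations using intersection cohomology. In higher rank with $n=0$, intersection cohomology depends on the degree already on a nonsingular curve \cite{MM}. We also leave open the following refinement, suggested by \cite{MSY}.

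\begin{question}
Are the relative Chow motives $\M(\Hb/\Acal)$ and $\M(\Hb'/\Acal)$ isomorphic?
\end{question}

\section{Cohomology of fine minimal models}

\subsection{Motivic Euler characteristics}\label{motives}

Let $\DM(B)$ be the category of constructible rational motives over $B$, with its six operations \cite{CD} and its Betti realization \cite{Ayo}. The formalism extends by \'etale descent to algebraic spaces and stacks \cite{Kha}. For $f\colon Y\to B$ representable and of finite type, put
\[
\M(Y/B)=f_*\Q,\qquad \M_c(Y/B)=f_!\Q.
\]
We omit $B$ when it is a point. Let $[Y]$ be the class of $\M_c(Y/B)$ in $K_0(B):=K_0(\DM(B))$. It is additive over stratifications, and $\LL=[\mathbb A^1_B]$ is invertible. We use the following facts.

\begin{enumerate}[(M1)]
\item A motive over a field vanishes if it vanishes over some extension. By continuity and localization, a motive on a variety $B$, or a class in $K_0(B)$, vanishes if it does so at every scheme-theoretic point \cite{CD}. For a motive on a complex variety it suffices to check the closed points, as one sees by descending to a countable subfield.

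\item Let $B$ be quasi-projective. Then $\DM(B)$ has a bounded weight structure \cite{Bon,Heb}. Its heart $\mathrm{Chow}(B)$ consists of the summands of finite sums of motives $\M(V/B)(i)[2i]$, with $V$ nonsingular and projective over $B$. The group $K_0(B)$ is the split Grothendieck group of $\mathrm{Chow}(B)$. The motive $\M_c(Y/B)$ has weights $\leq0$, and $\M(Y/B)$ has weights $\geq0$ if $Y$ is nonsingular.

\item If $V$ is nonsingular, connected and proper over $B$, then
\[
\mathrm{Hom}\big(\M_c(Y/B),\M(V/B)(i)[2i]\big)=\CH_{\dim V-i}(Y\times_BV),
\]
compatibly with composition of correspondences \cite{Jin,Kha}.

\item Multiplication by a positive integer on a connected commutative algebraic group in characteristic zero induces an automorphism of its motive \cite{AEH}.

\item Let $\DM^{\mathrm{ab}}\subset\DM(\C)$ be the thick subcategory generated by the Tate twists of motives of products of nonsingular projective curves. An object of $\DM^{\mathrm{ab}}$ with zero Betti realization is zero \cite[Theorem 1.12]{Wil}.
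\end{enumerate}

\begin{lemma}\label{affine}
If every reduced geometric fiber of $Y'\to Y$ is isomorphic to $\mathbb A^i$, then $[Y']=\LL^i[Y]$.
\end{lemma}

\begin{proof}
By (M1) we may assume that $Y$ is the spectrum of a field and that $Y'$ is reduced, hence smooth. The map $\Q\to\M(Y')$ is an isomorphism, because it is one over the algebraic closure. Now apply duality.
\end{proof}

\subsection{N\'eron models}

We keep the notation of Theorem \ref{general}. Until its proof, $A$ is a variety, so that $X$ and $X'$ are algebraic spaces. Put $D=A\setminus A^\circ$.

We have $h_*\Ocal_X=\Ocal_A$. So condition (a) says that $\lambda=h_*\omega_{X/A}$ is a line bundle and that $h^*\lambda\to\omega_{X/A}$ is an isomorphism. Over $A^\circ$, both $\lambda$ and $\lambda'=h'_*\omega_{X'/A}$ are the bundle of invariant top forms on the Jacobian of $\Sigma$.

\begin{lemma}\label{lambda}
This identification extends to an isomorphism $\lambda\cong\lambda'$ on $A$.
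\end{lemma}

\begin{proof}
Let $U\subset A$ be open. A section of $\omega_A\otimes\lambda$ over $U\cap A^\circ$ gives a top form $\eta$ on a dense open subset of $h^{-1}(U)$. This form extends to $h^{-1}(U)$ if and only if it is locally square integrable. Since $h$ is proper, this means that the fiber integral of $|\eta\wedge\bar\eta|$ is locally integrable on $U$. The fiber integral is the same for every torsor under the Jacobian. Hence $h_*\omega_X=h'_*\omega_{X'}$.
\end{proof}

Let $K\supseteq\C$ be a field and $R=K[[t]]$. Let $\gamma\in A(R)$ be an arc whose generic point lies in $A^\circ$. It gives a curve $\Sigma_\gamma$ over $K((t))$, with Picard varieties $P^e$. Choose a regular projective model $\Scal$ of $\Sigma_\gamma$ over $R$. It remains regular over $K'[[t]]$ for every field extension $K'/K$.

Let $V$ be the set of components of the geometric special fiber of $\Scal$. Let $m\in\Z^V$ be the vector of multiplicities and $Q$ the intersection matrix. The kernel of $Q$ on $\Q^V$ is $\Q m$. Put
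\[
\Psi^e=\{x\in\Z^V: m\cdot x=e\}/Q\Z^V.
\]
This is a finite set with an action of $\mathrm{Gal}(\bar K/K)$. It is either empty or a torsor under $\Psi^0$.

Every point of $P^e(\bar K((t)))$ is a line bundle. Extending it to the regular model and taking the multidegree gives a surjection $P^e(\bar K((t)))\to\Psi^e$. By Raynaud's theorem, this identifies $\Psi^0$ with the component group of the N\'eron model $\Ncal^0$ of $P^0$ \cite[9.6/1]{BLR}.

If $\Psi^e\neq\emptyset$, then $P^e$ has a point over a finite unramified extension. It therefore extends to a torsor $\Ncal^e$ under $\Ncal^0$ \cite[\S6.5]{BLR}. If $\Psi^e=\emptyset$, put $\Ncal^e=P^e$, with empty special fiber. In both cases $\Psi^e$ is the Galois set of geometric components of the special fiber $\Ncal^e_K$. For every extension $K'/K$ we have \cite[\S7.2]{BLR}
\[
\Ncal^e(K'[[t]])=P^e(K'((t))).
\]

Condition (b) enters only through the following claim, which we prove in \S\ref{claimproof}.

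\begin{lemma}\label{claim}
Suppose that $\Pic^e_{\Sigma/A^\circ}$ has a fine minimal model. If $\tau\in\mathrm{Gal}(\bar K/K)$ fixes an element of $\Psi^e$, then it fixes an element of $\Psi^1$.
\end{lemma}

\begin{corollary}\label{neron}
In the setting of Theorem \ref{general}, $[\Ncal^e_K]=[\Ncal^{e'}_K]$ in $K_0(\operatorname{Spec}K)$.
\end{corollary}

\begin{proof}
A fixed element of $\Psi^1$ has fixed multiples in all degrees. By Lemma \ref{claim}, the sets $(\Psi^e)^\tau$ and $(\Psi^{e'})^\tau$ are therefore both empty or both torsors under $(\Psi^0)^\tau$. So the rational permutation representations on $\Psi^e$ and $\Psi^{e'}$ have the same character. The corresponding finite \'etale $K$-schemes thus have isomorphic motives.

Let $J$ be the identity component of $\Ncal^0_K$. A connected component $T$ of $\Ncal^e_K$ is a torsor under $J_{K_1}$, where $K_1$ is its field of constants. The class of this torsor has finite order. Hence there is a map $T\to J_{K_1}$ which geometrically is multiplication by a positive integer. By (M1), (M4) and duality, $[T]=[J_{K_1}]$. Summing over $T$ gives $[\Ncal^e_K]=[J][\Psi^e]$, and likewise for $e'$.
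\end{proof}

\subsection{Jets}

For an algebraic space $Y$ of finite type over $R$, let $Y_N$ be the Weil restriction of $Y\otimes R/t^N$ to $K$. Thus $Y_N(K')=Y(K'[t]/t^N)$. We define the jet spaces $X_N$ and $A_N$ over $\C$ in the same way.

From now on $Y=X\times_{A,\gamma}\operatorname{Spec}R$. Then $Y_N$ is the fiber of $X_N\to A_N$ over $\gamma\bmod t^N$. Define $\delta\in\Z$ by the equality of lattices
\[
\det\operatorname{Lie}\Ncal^0=t^\delta\,\gamma^*\lambda^{-1}\quad\text{in }\det\operatorname{Lie}P^0.
\]
By Lemma \ref{lambda}, $\delta$ is the same for $X$ and $X'$. Fix $c\geq1$ such that the ideal of maximal minors of $dh$ contains $I_D^c\,\Ocal_X$, and likewise for $h'$.

The next result is a form of the change of variables formula \cite{DL,LS}. We include a proof because we need a bound on $N$ that is uniform in $\gamma$.

\begin{proposition}\label{jets}
Suppose that $\gamma$ has order at most $k$ along $D$, and let $N>2ck$. Then
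\[
[Y_N]=\LL^{q(N-1)-\delta}\,[\Ncal^e_K]\quad\text{in }K_0(\operatorname{Spec}K).
\]
\end{proposition}

\begin{proof}
Put $\ell=ck$. In this proof an arc is a point with values in $R'=K'[[t]]$, for an algebraically closed extension $K'$ of $K$. For an arc $y$ of $Y$, the map $dh\colon y^*T_X\to\gamma^*T_A\otimes R'$ has a free kernel $T_y$ of rank $q$. Its cokernel has length $j(y)\leq\ell$, the order along $y$ of the ideal of maximal minors. Taking determinants gives
\begin{equation}\label{lattice}
\gamma^*\lambda^{-1}\otimes R'=t^{j(y)}\det T_y.
\end{equation}

\emph{Step 1: stabilization.} Let $\nu>\ell$ and $\nu+\ell\leq N\leq2\nu$. In formal coordinates on $X$ and $A$, the space $Y$ is given by the equations $h(x)=\gamma$. By Hensel's lemma, a solution modulo $t^N$ agrees modulo $t^{N-\ell}$ with an exact solution. So the image of $Y_N\to Y_\nu$ is the set of truncations of arcs. Let $\bar Y^j_\nu$ be the constructible subset of this image on which $j(y)=j$.

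Since $N\leq2\nu$, the fiber over the truncation of $y$ consists of the points $y+t^\nu v$ with $dh(v)\equiv0\bmod t^{N-\nu}$. The elementary divisors of $dh$ have exponents at most $\ell\leq N-\nu$. Hence this fiber is an affine space of dimension $q(N-\nu)+j(y)$. Lemma \ref{affine} gives
\begin{equation}\label{stable}
\LL^{-qN}[Y_N]=\LL^{-q\nu}\sum_j\LL^j[\bar Y^j_\nu].
\end{equation}
For $N>2\ell$, the choice $\nu=N-\ell$ is allowed for both $N$ and $N+1$. So the left side of \eqref{stable} is independent of $N>2\ell$, and we may take $\nu$ as large as we like. If $\Psi^e=\emptyset$, then $Y$ has no arcs and we are done. Assume that $\Psi^e\neq\emptyset$.

\emph{Step 2: a common model.} The closure of the diagonal of $P^e$ in $\Ncal^e\times_RY$ is proper over $\Ncal^e$. By Chow's lemma it is dominated by a blow-up of $\Ncal^e$ centered in the special fiber. Apply N\'eron smoothening to this blow-up and take the smooth locus \cite[\S\S3.1, 3.6]{BLR}. We obtain a smooth separated $R$-scheme $W$ of finite type, with maps
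\[
Y\xleftarrow{\ \rho\ }W\xrightarrow{\ \rho_0\ }\Ncal^e
\]
which are isomorphisms on generic fibers and bijections on arcs.

For an arc $w$ of $W$, let $i(w)$ be the length of the cokernel of $d\rho\colon w^*T_{W/R}\to T_{\rho(w)}$. Define $i_0(w)$ similarly using $\rho_0$. These are the orders along $w$ of Fitting ideals containing a power of $t$. So for large $\nu$ they are constructible functions on $W_\nu$. Computing $\det w^*T_{W/R}$ through $\rho$ and through $\rho_0$, and using \eqref{lattice}, we get
\begin{equation}\label{orders}
i(w)-j(\rho(w))=i_0(w)+\delta.
\end{equation}

\emph{Step 3: change of variables.} The closed subschemes $\Delta_W\subseteq W\times_YW$ of $W\times_RW$ have the same generic fiber. So $t^bI_{\Delta_W}\subseteq I_{W\times_YW}$ for some $b\geq1$. This has two consequences. First, $t^b$ kills $\Omega_{W/Y}$. Second, two arcs of $W$ with the same image in $Y_\nu$ agree modulo $t^{\nu-b}$.

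Let $\nu\geq2b$. The reduced fiber of $W_\nu\to Y_\nu$ through $w$ then consists of the points $w+t^{\nu-b}v$ with $d\rho(v)\equiv0\bmod t^b$. The lattice $T_{\rho(w)}$ is saturated in $\rho(w)^*T_X$, and the elementary divisors of $d\rho$ have exponents at most $b$. So this fiber is an affine space of dimension $i(w)$. The same argument applies to $\rho_0$.

Let $W_\nu^{i,j}$ and $W_\nu^{i_0}$ be the level sets of the indicated functions. By Lemma \ref{affine} and \eqref{orders},
\[
\sum_j\LL^j[\bar Y^j_\nu]=\sum_{i,j}\LL^{j-i}[W_\nu^{i,j}]
=\LL^{-\delta}\sum_{i_0}\LL^{-i_0}[W_\nu^{i_0}]
=\LL^{-\delta}[\Ncal^e_\nu]=\LL^{q(\nu-1)-\delta}[\Ncal^e_K].
\]
Substituting in \eqref{stable} completes the proof.
\end{proof}

We now deduce Theorem \ref{general}, assuming Lemma \ref{claim}.

\begin{proof}[Proof of Theorem \ref{general}]
Suppose first that $A$ is a variety. For $N>2ck$, let $B\subset X_N$ and $B'\subset X'_N$ be the loci of jets whose images in $A_N$ have order greater than $k$ along $D$. By \cite{Mus}, the codimension of $B$ is at least $k+1$ times the log canonical threshold of $I_D\Ocal_X$. The same holds for $B'$. Choose $k$ such that both codimensions exceed $\dim X$, and fix $N>2ck$. Then
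\[
\dim B,\ \dim B'<s:=(N-1)\dim X.
\]

Consider a scheme-theoretic point of $A_N$ of order at most $k$ along $D$, with residue field $K$. It lifts to an arc $\gamma\in A(K[[t]])$. By Proposition \ref{jets} and Corollary \ref{neron}, the fibers of $X_N$ and $X'_N$ over this point have the same class. Applying (M1) and pushing forward to $A$, we obtain $[X_N\setminus B]=[X'_N\setminus B']$. Since $[X_N]=\LL^s[X]$ and $[X'_N]=\LL^s[X']$, we conclude that
\begin{equation}\label{error}
[X]-[X']=\LL^{-s}\big([B]-[B']\big)\quad\text{in }K_0(A).
\end{equation}

Form the quotient of $\mathrm{Chow}(A)$ by the morphisms with zero Betti realization, and let $\mathcal C$ be its idempotent completion. It maps faithfully to $D^b_c(A,\Q)$, so its Hom spaces are finite-dimensional. Hence $\mathcal C$ has the Krull--Schmidt property, and its split Grothendieck group is free on the indecomposable objects. By (M2), the motives $\M(X/A)$ and $\M(X'/A)$ lie in $\mathrm{Chow}(A)$, and \eqref{error} holds in this free group.

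By resolution of singularities, the right side of \eqref{error} is an integral combination of motives $\M(V/A)(s)[2s]$, with $V$ nonsingular, projective over $A$ and of dimension less than $s$. Their realizations have cohomology sheaves only in negative degrees. The complexes $Rh_*\Q$ and $Rh'_*\Q$ have cohomology sheaves only in nonnegative degrees. So no indecomposable object occurs on both sides of \eqref{error}, and both sides vanish. Therefore $\M(X/A)\cong\M(X'/A)$ in $\mathcal C$. By (M3), this isomorphism is induced by a cycle.

If $A$ is a stack, let $U\to A$ be a frame bundle which is a quasi-projective variety. The pullbacks $X_U$ and $X'_U$ are fine minimal models, so there is a cycle $Z_U$ as required over $U$. Since $U$ is open in a vector bundle over $A$, the class $Z_U$ is the pullback of a class $Z$ on $X\times_AX'$. The map $Rh_*\Q\to Rh'_*\Q$ induced by $Z$ is an isomorphism, because its pullback to $U$ is one.
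\end{proof}

\subsection{Proof of the claim on components}\label{claimproof}

\begin{proof}[Proof of Lemma \ref{claim}]
We first record the following property.
\begin{itemize}
\item[$(\dagger)$] Let $K'/K$ be a field extension and $x\in P^e(K'((t)))$. There is an extension $K''$ of $K'$, in which $K'$ is algebraically closed, such that $x$ is represented by a line bundle over $K''((t))$.
\end{itemize}
Indeed, $x$ extends to $X(K'[[t]])$ by properness. By (b), the obstruction to representing $x$ by a line bundle comes from $\mathrm{Br}(K'[[t]])=\mathrm{Br}(K')$. Take for $K''$ the function field of a corresponding Severi--Brauer variety.

\emph{Step 1: the vector $m$ is primitive.} For this step we may assume $K=\bar K$. Since $\Psi^e\neq\emptyset$, the curve $\Sigma_\gamma$ has a line bundle of degree $e$. Hence $(\dagger)$ also holds for $P^0$.

In residue characteristic zero, $\Scal/R$ is cohomologically flat \cite[Theorem 7.2.1]{Ray}. So $H^0(\Scal_K,\Ocal)=K$, and the connected group $\Pic^\circ(\Scal_K)$ of line bundles of multidegree zero has dimension $q$. The N\'eron model $\Ncal^0$ is the quotient of the degree zero part of $\Pic_{\Scal/R}$ by the closure of the generic identity \cite[9.5/4]{BLR}. This gives a surjection
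\[
u\colon\Pic^\circ(\Scal_K)\to J
\]
onto the identity component of $\Ncal^0_K$. By dimension, $u$ is an isogeny.

Let $K'=K(J)$, and lift the generic point of $J$ to $\Ncal^0(K'[[t]])$. By $(\dagger)$, the lift becomes a line bundle over some $K''((t))$. Its class in $\Psi^0$ is trivial, so it extends to a line bundle of multidegree zero on $\Scal_{K''[[t]]}$. Restriction to the special fiber gives a $K''$-point of $\Pic^\circ(\Scal_K)$ above the generic point of $J$. As $K'$ is algebraically closed in $K''$, the isogeny $u$ has degree one.

Write $\Scal_K=\mu F$ as divisors, where $\mu=\gcd(m_v)$. The bundle $\Ocal(F)$ has multidegree zero and is trivial on the generic fiber. So its restriction to $\Scal_K$ lies in $\ker u$ and is trivial. If $\mu>1$, the canonical section of $\Ocal(F)$ then gives a nonzero nilpotent element of $H^0(\Scal_K,\Ocal)=K$. This is impossible, so $\mu=1$.

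\emph{Step 2: every $\psi\in(\Psi^e)^\tau$ has a $\tau$-invariant representative in $\Z^V$.} Let $K_1=\bar K^\tau$. The component of the special fiber of $\Ncal^e$ indexed by $\psi$ is a geometrically irreducible variety over $K_1$. Let $K'$ be its function field. Lift its generic point to $\Ncal^e(K'[[t]])$, apply $(\dagger)$, and extend the resulting line bundle to $\Scal_{K''[[t]]}$. Its multidegree represents $\psi$ and is invariant under the absolute Galois group of $K''$. That group surjects onto $\mathrm{Gal}(\bar K/K_1)$, because $K_1$ is algebraically closed in $K''$. So the multidegree is $\tau$-invariant.

By hypothesis $(\Psi^e)^\tau\neq\emptyset$. Taking differences, we see that every element of $(\Psi^0)^\tau$ also has an invariant representative.

\emph{Step 3: duality.} By Step 1, $\Z^V/\Z m$ is a lattice. The form $Q$ is nondegenerate on it, and the dual lattice is $m^\perp\subset\Z^V$. Its discriminant group is $\Psi^0$. So $\Psi^0$ carries the perfect $\tau$-invariant pairing
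\[
\langle x,y\rangle=x\cdot f\in\Q/\Z,\qquad\text{where }f\in\Q^V\text{ and }Qf=y;
\]
compare \cite{BL}. The annihilator of $(\Psi^0)^\tau$ is $(\tau-1)\Psi^0$.

Choose $z\in\Z^V$ with $m\cdot z=1$. Given a class in $(\Psi^0)^\tau$, choose an invariant representative $y$. By averaging, choose an invariant $f$ with $Qf=y$. Then
\[
\langle\tau z-z,y\rangle=(\tau z-z)\cdot f=0.
\]
Hence $\tau z-z=\tau x-x$ in $\Psi^0$ for some $x\in\Psi^0$. The class $z-x\in\Psi^1$ is fixed by $\tau$.
\end{proof}

\section{Geometry of universal Hitchin systems}

\subsection{Minimality}

\begin{proposition}\label{minimal}
Let $\sigma$ be a fine stability condition preserved by $G\subseteq S_n$, and put $\Hb=\Hb^{r,d}_{g,n}(\sigma)$. Then $\Hb\to\mathfrak M$ is smooth. Moreover, $[\Hb/G]\to[\Acal/G]$ is a fine minimal model for the family of nonsingular spectral curves, in degree $e=d+\binom r2(2g-2+n)$.
\end{proposition}

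\begin{proof}
\emph{The base.} The bundle $L^{\otimes3}$ is very ample on every stable curve. So the stabilizers of $[\Mbar_{g,n}/G]$ act faithfully on $\pi_*L^{\otimes3}$. Its frame bundle is therefore an algebraic space, affine over the projective coarse moduli space. It is thus a quasi-projective variety, and so is its pullback to $[\Acal/G]$.

The open set $\Acal^\circ$ is nonempty. This is clear for $r=1$. For $r\geq2$ and $C$ nonsingular, $L^{\otimes r}$ has degree at least $2g$. So it has a section $a$ with simple zeros, and the curve $y^r=a$ is nonsingular. Spectral curves are connected because $\deg L>0$.

\emph{The gerbe.} Over $\Acal^\circ$, the stack $\sigma$ is the degree $e$ Picard stack of the spectral curves \cite{BNR}. So $[\sigma/G]\to[\Hb/G]$ is the gerbe required in (b). The map $h$ is representable by (ii) and proper by (iii).

\emph{Smoothness.} Write $\End\,E=\Ocal\oplus\mathcal F$, with $\mathcal F$ the trace-free part. Splitting off the trace of $\theta$ exhibits $\mathfrak H^{r,d}$ as the pullback of the vector bundle $\pi_*L$ to the stack of trace-free Higgs bundles. Deformations of the latter, relative to $\mathfrak M$, are governed by the complex
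\[
\End\,E\xrightarrow{[\theta,-]}\mathcal F\otimes L.
\]
By Serre duality, its $\mathbb H^2$ is dual to the space of trace-free endomorphisms of $(E,\theta)$ vanishing at the markings. By (ii), all endomorphisms of an object of $\sigma$ are scalars, so this space is zero. Hence $\sigma$ and $\Hb$ are smooth over $\mathfrak M$, and in particular nonsingular.

\emph{The canonical bundle.} An unstable curve in $\mathfrak M$ has at least two nodes. By smoothness, such curves occur in codimension at least two in $\sigma$, and we may discard them. The determinant of the tangent complex of $\sigma$ relative to $\Mbar_{g,n}$ is then
\[
(\det R\pi_*\Ocal)^{-1}\otimes\det\pi_*L\otimes(\det R\pi_*\mathcal F)^{-1}\otimes\det R\pi_*(\mathcal F\otimes L).
\]
The bundle $\mathcal F$ is self-dual and has trivial determinant. The residue sequence and Serre duality give
\[
\det R\pi_*(\mathcal F\otimes L)\cong\det R\pi_*(\mathcal F\otimes\omega_\pi)\otimes\bigotimes_i\det p_i^*\mathcal F\cong\det R\pi_*\mathcal F.
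\]
So the determinant above is pulled back from $\Mbar_{g,n}$. Pullback along the gerbe $\sigma\to\Hb$ is injective on Picard groups, and the relative tangent complex of the gerbe is $\Ocal[1]$. Hence $\omega_{\Hb}$ is pulled back from $\Mbar_{g,n}$.

Finally, condition (a) says that $h_*\omega$ is invertible and that $h^*h_*\omega\to\omega$ is an isomorphism. This is \'etale local on the base, so it descends to the quotient by $G$.
\end{proof}

\subsection{Stability conditions from polarizations}

This subsection provides examples, and is not used in the proof of Theorem \ref{main}. Put $\chi=d+r(1-g)$. As in the rank one theory of \cite{KP}, a \emph{polarization} is a $\Q$-line bundle $\phi$ on the universal stable curve, here of fiber degree $\chi/r$. Write $\phi_v$ for its degree on a component $C_v$. We call $\phi$ \emph{nondegenerate} if, on every stable curve,
\[
\sum_vs_v\phi_v\notin\Z
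\]
for all integers $0\leq s_v\leq r$ which are neither all $0$ nor all $r$.

If $\gcd(\chi,r(2g-2+n))=1$, the appropriate multiple of $L$ is nondegenerate and $S_n$-invariant. If $n\geq1$ and $\gcd(r,d)=1$, take
\[
\phi=\tfrac\chi r\,p_1+\epsilon\big(L-(2g-2+n)p_1\big)
\]
with $\epsilon>0$ small and rational. When $p_1\in C_w$, the sum above equals $\chi s_w/r+\epsilon\sum_v(s_v-s_w)\deg L|_{C_v}$. The first term is not an integer if $0<s_w<r$. Otherwise it is an integer, and the second term is small and nonzero. So $\phi$ is nondegenerate.

Let $\mathrm{st}$ denote the contraction of $C$ to its stable model. An object $(C,E,\theta)$ is a \emph{Gieseker--Higgs bundle} if $\det E$ is $\mathrm{st}$-ample, $\mathrm{st}^*\mathrm{st}_*E\to E$ is surjective, and $F=\mathrm{st}_*E$ is torsion-free. These conditions define an open substack of $\mathfrak H^{r,d}$. Let $\sigma_\phi$ be the further open substack where
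\[
\chi(F')<\sum_v\operatorname{rk}_{C_v}(F')\,\phi_v\quad\text{for all $\theta$-invariant subsheaves }0\neq F'\subsetneq F.
\]

\begin{proposition}\label{exist}
If $\phi$ is nondegenerate, then $\sigma_\phi$ is a fine stability condition.
\end{proposition}

\begin{proof}
We use two results of \cite{DH}. The map $\mathrm{st}_*$, from the stack of Gieseker--Higgs bundles to the stack of torsion-free Higgs sheaves of uniform rank $r$ on stable curves, is proper and schematic. The Hitchin map on the stack of Gieseker--Higgs bundles is flat.

Higgs bundles over $\Acal^\circ$ are stable and form an irreducible stack. By flatness they are dense in $\sigma_\phi$. Invariance under scaling is clear, so (i) holds. A stable Higgs sheaf has only scalar automorphisms and $\mathrm{st}_*$ is representable, so (ii) holds.

By Cayley--Hamilton, $(F,\theta)$ is a pure sheaf on the spectral curve. Choose $k$ such that $\phi+kL$ is relatively ample. Our condition is Simpson stability of $F\otimes L^{\otimes k}$ with respect to the pullback of $\phi+kL$. Having uniform rank $r$ over the stable curve is an open and closed condition on flat families of pure sheaves. For such sheaves, semistability implies stability by nondegeneracy. So their rigidified moduli stack is proper over $\Acal$, by \cite[Theorem 1.21]{Sim} applied \'etale locally to the family of spectral curves. Composing with the proper map induced by $\mathrm{st}_*$ gives (iii).
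\end{proof}

\section{Stratifications of the nilpotent cone}

\subsection{Contraction}

The following is Springer's contraction argument \cite{Spr}.

\begin{lemma}\label{contract}
Let $p\colon A\to S$ be a vector bundle with zero section $o$, on which $\Gm$ acts linearly with positive weights. Let $h\colon X\to A$ be proper, representable and $\Gm$-equivariant. Then the natural map $p_*h_*\Q\to o^*h_*\Q$ is an isomorphism. That is, $\M(X/S)\cong\M(h^{-1}(o(S))/S)$.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the extension by zero of the restriction of $h_*\Q$ to $A\setminus o(S)$. We must show that $p_*\mathcal G=0$. Let $a,\mathrm{pr}\colon\mathbb A^1\times A\to A$ be the extended action and the projection. Put $\tilde p=pa=p\,\mathrm{pr}$.

The motive $a^*\mathcal G$ vanishes on $\{0\}\times A$ and is identified with $\mathrm{pr}^*\mathcal G$ on $\Gm\times A$. This gives a map $a^*\mathcal G\to\mathrm{pr}^*\mathcal G$, and hence an endomorphism
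\[
p_*\mathcal G\to\tilde p_*a^*\mathcal G\to\tilde p_*\mathrm{pr}^*\mathcal G\cong p_*\mathcal G.
\]
By homotopy invariance, the last isomorphism is restriction to any point of $\mathbb A^1$. Restricting to $1$ shows that the endomorphism is the identity. Restricting to $0$ shows that it is zero.
\end{proof}

\subsection{Generation by curves}

We need a property that passes to arbitrary open substacks, since $\sigma$ is not given explicitly. We use a variant of the Chow--K\"unneth generation property of Bae--Schmitt \cite{BS}. Stacks in this subsection have affine stabilizers, and Chow groups are those of \cite{Kre}.

\begin{defin}
A stack $\mathcal Y$ of finite type is \emph{generated by curves} if, for every stack $T$ of finite type, $\CH_*(\mathcal Y\times T)$ is spanned by compositions of correspondences
\[
\alpha\in\CH_*(\mathcal Y\times B),\qquad\beta\in\CH_*(B\times T),
\]
where $B$ runs over products of nonsingular projective curves. A stack locally of finite type is generated by curves if all its open substacks of finite type are.
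\end{defin}

The property depends only on the reduced stack. It holds for a product of nonsingular projective curves, by taking $\alpha$ to be the diagonal.

\begin{lemma}\label{perm}
Generation by curves passes:
\begin{enumerate}[(1)]
\item to open substacks and to products;
\item from the strata of a finite stratification to the whole stack;
\item from the source to the target of a projective surjection;
\item from the base to the total space of a torsor under a vector bundle stack;
\item from the total space to the base of a torsor under a torus.
\end{enumerate}
\end{lemma}

\begin{proof}
Flat pullback and projective pushforward in the variable $\mathcal Y$ commute with composition. So (2) and the first part of (1) follow from excision. For products, apply the definition to one factor at a time. For (3), pushforward along a projective surjection is surjective on rational Chow groups \cite[I, Appendix B]{BS}.

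For (4), flat pullback is surjective. Indeed, by excision we may assume that the base is the quotient of an affine scheme by a general linear group. The torsor is then trivial, and \cite[Proposition 4.3.2]{Kre} applies.

For (5), it suffices to treat a $\Gm$-torsor $\mathcal Y'\to\mathcal Y$. There is an exact sequence
\[
\CH_{k+1}(\mathcal Y\times T)\xrightarrow{c_1}\CH_k(\mathcal Y\times T)\to\CH_{k+1}(\mathcal Y'\times T)\to0.
\]
The span of the compositions on $\mathcal Y\times T$ is stable under $c_1$. It surjects onto the corresponding span for $\mathcal Y'$, since every class on $\mathcal Y'\times B$ is pulled back from $\mathcal Y\times B$. We conclude by descending induction on $k$.
\end{proof}

In particular, Jacobians and $B\Gm$ are generated by curves. The next proof adapts to root stacks the stratification by Jordan type of Schiffmann and Mozgovoy--Schiffmann \cite{Sch,MS}.

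\begin{lemma}\label{orbi}
Let $\mathcal X$ be a root stack of a nonsingular connected projective curve along finitely many points, and let $M$ be a line bundle on $\mathcal X$. The stack of coherent sheaves $E$ on $\mathcal X$ with a nilpotent map $\theta\colon E\otimes M^{-1}\to E$ is generated by curves.
\end{lemma}

\begin{proof}
We first treat the stack $\Coh=\coprod_k\Coh_k$ of coherent sheaves, where $k$ is the rank. Since $\mathrm{Ext}^2$ vanishes on $\mathcal X$, the stack of short exact sequences is a vector bundle stack over $\Coh\times\Coh$. We use Lemma \ref{perm} throughout.

Stratify $\Coh_0$ by the length of the part supported at the stacky points. This reduces us to sheaves supported entirely at these points, or entirely on their complement $\mathcal X^\circ$. In either case the stack of composition series is projective and surjective over the stack of sheaves. It is a union of iterated vector bundle stacks over products of copies of $B\Gm$, respectively of $\mathcal X^\circ\times B\Gm$. So $\Coh_0$ is generated by curves.

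Stratify $\Coh_1$ by the numerical class of the torsion subsheaf. The strata are vector bundle stacks over products of components of $\Coh_0$ and of the Picard stack. Each component of the Picard stack is a Jacobian times $B\Gm$. So $\Coh_1$ is generated by curves.

Let $U\subset\Coh_k$ be open of finite type, with $k\geq2$. A sufficiently negative line bundle embeds in every sheaf of $U$. So a relative Quot scheme, parametrizing rank one subsheaves of a fixed numerical class, is projective and surjective over $U$. It is open in a vector bundle stack over $\Coh_1\times\Coh_{k-1}$. By induction, $\Coh$ is generated by curves.

Now let $\mathfrak N_s$ be the stack of pairs $(E,\theta)$ with $\theta^s=0$ such that the cokernels of all powers of $\theta$ are flat over the base. It is the disjoint union of the flattening strata of the stack of pairs with $\theta^s=0$. So it suffices to treat $\mathfrak N_s$. We use induction on $s$, starting from the point $\mathfrak N_0$.

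Put $E_0=\ker(E\to E\otimes M)$ and $E'=E/E_0$. Then $\theta$ induces an injection $\iota\colon E'\otimes M^{-1}\to E$, which lifts the induced field $\theta'$ on $E'$. A lift $\iota$ is injective if and only if its restriction $\ker\theta'\to E_0$ is injective. So an object of $\mathfrak N_s$ is equivalent to the following data:
\begin{itemize}
\item an object $(E',\theta')$ of $\mathfrak N_{s-1}$ and a coherent sheaf $F$;
\item an extension $0\to\ker\theta'\to E_0\to F\to0$;
\item an extension $E$ of $E'$ by $E_0$, together with an identification of its restriction to $\im\theta'$ with the pushout of
\[
0\to\ker\theta'\to E'\otimes M^{-1}\to\im\theta'\to0
\]
along $\ker\theta'\to E_0$.
\end{itemize}
This description is valid in families. Indeed, $\coker\theta$ is an extension of $\coker\theta'$ by $F$, and $\coker\theta^k$ is an extension of $\coker\theta$ by a twist of $\coker(\theta')^{k-1}$. So the flatness conditions on the two sides agree.

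The second datum varies in a vector bundle stack. Since $\mathrm{Ext}^2=0$, the third varies in a torsor under the vector bundle stack of extensions of $\coker\theta'$ by $E_0$. Hence generation by curves passes from $\mathfrak N_{s-1}\times\Coh$ to $\mathfrak N_s$.
\end{proof}

\begin{lemma}\label{nodal}
Let $L$ be a line bundle on a projective nodal curve $C$. The stack of vector bundles $E$ of rank $r$ on $C$ with a nilpotent map $\theta\colon E\to E\otimes L$ is generated by curves.
\end{lemma}

\begin{proof}
Trivialize the fiber of $L$ at each node, and stratify by the Jordan types of $\theta$ at the nodes. Each reduced stratum maps to the reduced stack $\mathcal Y$ of nilpotent pairs on the normalization having these Jordan types at the preimages $x$ of the nodes. The gluing data are the invertible linear maps intertwining the two values of $\theta$ at each node. So the stratum is open in a vector bundle over $\mathcal Y$. It suffices to treat $\mathcal Y$, one component of the normalization at a time.

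Let $\mathcal X$ be the $r$-th root stack of such a component along the points $x$. A vector bundle on $\mathcal X$ is a vector bundle $E$ on the component with flags $0=F_0\subseteq\dots\subseteq F_r=E_x$. A Higgs field on $\mathcal X$ with values in $M=L(-\sum\frac1rx)$ is a Higgs field on $E$ with $\theta_xF_k\subseteq F_{k-1}$ for all $x$ and $k$.

For such a field we have $F_k\subseteq\ker\theta_x^k$, and equality for all $x$ and $k$ is an open condition. On this open locus the flags are determined by $\theta$, and their dimensions record the Jordan types. So $\mathcal Y$ is, up to reduced structure, an open substack of the stack in Lemma \ref{orbi}.
\end{proof}

\subsection{The nilpotent cone of a stable curve}

Fix a fine stability condition $\sigma$ and a stable curve $C\in\Mbar_{g,n}(\C)$. Let $\Hb_C\to\Acal_C$ be the fiber of the Hitchin system over $C$. Let $\Lambda_C\subset\Hb_C$ be the preimage of $0$. It is a proper algebraic space.

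\begin{proposition}\label{abelian}
The motive $\M(\Lambda_C)$ lies in $\DM^{\mathrm{ab}}$.
\end{proposition}

\begin{proof}
Let $\mathfrak E$ be the fiber of $\mathfrak M\to\Mbar_{g,n}$ over $C$. A point $\alpha$ of $\mathfrak E$ is a curve $C_\alpha$, determined by the lengths of the chains inserted at the nodes of $C$. Its stabilizer is a torus $T_\alpha$. Let $\Lambda_\alpha\subset\Lambda_C$ be the preimage of $\alpha$. Only finitely many $\Lambda_\alpha$ are nonempty, and they stratify $\Lambda_C$.

\emph{Step 1: $\Lambda_\alpha$ is generated by curves.} There is a $T_\alpha$-torsor $\Lambda'_\alpha\to\Lambda_\alpha$ which is the rigidification of an open substack of the stack of nilpotent Higgs bundles on $C_\alpha$. Add to the data a nonzero vector in the fiber of $E$ at a fixed point of $C_\alpha$. The resulting space is generated by curves, by Lemmas \ref{nodal} and \ref{perm}. It is a Severi--Brauer fibration over $\Lambda'_\alpha$. Now apply parts (3) and (5) of Lemma \ref{perm}.

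\emph{Step 2: closures of strata.} Let $t_x$ be the smoothing parameter of a node $x$ of $C$. Let $t_{x,0},t_{x,1},\dots$ be those of the nodes above $x$ on a curve in $\mathfrak E$. In suitable versal coordinates, stabilization is given by $t_x=\prod_it_{x,i}$, and by the identity in the remaining directions. So $\mathfrak E$ has smooth charts
\[
\Big\{\prod_it_{x,i}=0\text{ for all }x\Big\},
\]
in which the closure of any point $\alpha$ is a union of coordinate subspaces. The normalization $\mathfrak E_\alpha$ of this closure is therefore nonsingular. The map $\mathfrak E_\alpha\to\mathfrak E$ is finite and is an isomorphism over $\alpha$. Since $T_\beta$ is connected, the reduced preimage of any point $\beta$ is a disjoint union of copies of $BT_\beta$.

Put $W_\alpha=\Hb_C\times_{\mathfrak E}\mathfrak E_\alpha$. By Proposition \ref{minimal} this is a nonsingular algebraic space. It is proper over $\Acal_C$, equivariantly for the scaling of $\theta$. Let $\bar\Lambda_\alpha\subset W_\alpha$ be the fiber over $0$. It is stratified by one copy of $\Lambda_\alpha$ and by copies of spaces $\Lambda_\beta$ for which $C_\beta$ has more nodes. By Step 1, $\bar\Lambda_\alpha$ is generated by curves.

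\emph{Step 3: purity.} Lemma \ref{contract} gives $\M(W_\alpha)\cong\M(\bar\Lambda_\alpha)=\M_c(\bar\Lambda_\alpha)$. By (M2) this motive has weight zero. So it admits a split injection into a sum of motives $\M(T)(i)[2i]$, with $T$ nonsingular and projective. By (M3), the injection is given by cycles on the spaces $\bar\Lambda_\alpha\times T$.

Since $\bar\Lambda_\alpha$ is generated by curves, the injection factors through a finite sum of motives $\M(B)(j)[2j]$, with $B$ a product of curves. So $\M_c(\bar\Lambda_\alpha)$ is a summand of this sum, and it lies in $\DM^{\mathrm{ab}}$.

The localization triangles and descending induction on the number of nodes now give $\M_c(\Lambda_\alpha)\in\DM^{\mathrm{ab}}$ for all $\alpha$. Hence $\M(\Lambda_C)=\M_c(\Lambda_C)$ lies in $\DM^{\mathrm{ab}}$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
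By Proposition \ref{minimal}, Theorem \ref{general} applies to $[\Hb/G]$ and $[\Hb'/G]$ over $[\Acal/G]$. It gives a cycle $Z$. By (M3) we obtain a $G$-equivariant morphism
\[
Z\colon\M(\Hb/\Acal)\to\M(\Hb'/\Acal)
\]
whose realization $Rh_*\Q\to Rh'_*\Q$ is an isomorphism.

Let $\mathcal K$ be the cone of $Z$. Let $p\colon\Acal\to\Mbar_{g,n}$ be the projection and $o$ the zero section. By Lemma \ref{contract} and naturality, $p_*\mathcal K\cong o^*\mathcal K$. By proper base change, the fiber of $o^*\mathcal K$ at a stable curve $C$ is the cone of a map
\[
\M(\Lambda_C)\to\M(\Lambda'_C).
\]
This cone has zero Betti realization, and it lies in $\DM^{\mathrm{ab}}$ by Proposition \ref{abelian}. So it vanishes by (M5). Applying (M1) on an \'etale atlas of $\Mbar_{g,n}$ gives $p_*\mathcal K=0$. Thus $p_*Z$ is an isomorphism $\M(\Hb/\Mbar_{g,n})\cong\M(\Hb'/\Mbar_{g,n})$.

Taking Betti and motivic cohomology gives the stated isomorphisms of modules. The map on Betti cohomology respects Hodge structures because it is induced by an algebraic cycle. It respects the perverse filtrations because it comes from an isomorphism of complexes on $\Acal$.
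\end{proof}

\appendix
\section{Integral coefficients}\label{app}

Let $\mathcal J^d_g\to\mathcal M_g$ be the universal Jacobian of degree $d$.

\begin{proposition}
Let $g\geq3$. Suppose that an integral cycle $Z$ of codimension $g$ on $\mathcal J^d_g\times_{\mathcal M_g}\mathcal J^{d'}_g$ induces isomorphisms on the integral homology of the fibers. Then $d'\equiv\pm d\pmod{2g-2}$.
\end{proposition}

\begin{proof}
Let $P$ and $P'$ be the generic fibers. Since $Z$ is an isomorphism on $H_0$, it sends a point of $P$ to a zero-cycle of degree $\pm1$ on $P'$. After changing the sign of $Z$, we may assume that the degree is $1$.

A zero-cycle of degree one on a torsor under an abelian variety has a sum, which is a point of the torsor. Applying this at the generic point of $P$ gives a rational map, hence a morphism, $P\to P'$. It induces the same map as $Z$ on Albanese varieties, and so on $H_1$. It is therefore an isomorphism.

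A rational map from a nonsingular space to a torsor under an abelian scheme, over a common base, is everywhere defined \cite[\S8.4]{BLR}. So $\mathcal J^d_g\cong\mathcal J^{d'}_g$ over $\mathcal M_g$. By \cite[Lemma 8.1]{Cap}, this forces $d'\equiv\pm d\pmod{2g-2}$.
\end{proof}

For $g=6$ and $n=0$, fine compactified Jacobians exist in degrees $6$ and $8$, and $8\not\equiv\pm6\pmod{10}$. So Theorem \ref{main} and the relative statement of Corollary \ref{jac} fail with integral coefficients.

\end{document}
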